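\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Quasisymmetries below dimension two]{Quasisymmetries of spaces of\\ conformal dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\R{{\mathbb R}}
\newcommand\N{{\mathbb N}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}
\newcommand\osc{\operatorname{osc}}
\newcommand\QS{\operatorname{QS}}
\newcommand\eps{\epsilon}
\newcommand\sub{\subseteq}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{abstract}
We prove that a quasisymmetric homeomorphism between compact annularly connected spaces of Assouad dimension less than two is quasi-M\"obius, with a distortion function that does not depend on the map. This implies that a one-ended hyperbolic group is quasi-isometrically rigid if its boundary has no local cut points and has conformal dimension less than two. We show that generic groups with $m$ generators and $n$ relators, $1\le n\le m-2$, have these properties.
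\end{abstract}

\maketitle

\section{Introduction}
\noindent
A homeomorphism between metric spaces is \emph{quasisymmetric} if it changes ratios of distances in a controlled way, and \emph{quasi-M\"obius} if it does so for cross-ratios. In both cases the control is given by a distortion function $\eta$ that may depend on the map (see Section~\ref{s:prelim}). A \emph{quasisymmetry} of a space $X$ is a quasisymmetric homeomorphism of $X$ onto itself. These maps form a group $\QS(X)$.

The circle and the $2$-sphere have quasisymmetries of arbitrarily large distortion. Many Sierpi\'nski carpets behave in the opposite way. For example, Bonk, Lyubich and Merenkov \cite{BLM} proved that every quasisymmetry of a carpet Julia set of a postcritically-finite rational map is a M\"obius transformation. The proofs of such theorems start from the peripheral circles of the carpet, which every homeomorphism must permute. A space such as the Menger curve has no distinguished subsets of this kind.

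We show that a bound on the distortion needs neither peripheral circles, nor planarity, nor dynamics. It holds for every space that has dimension less than two and, in a quantitative sense, no local cut points.

\subsection{Statement of main results}
We write
$$A(p,r,R)=\{x: r\le d(p,x)\le R\}.$$
A metric space $(X,d)$ with more than one point is \emph{$\lambda$-annularly connected}, where $\lambda\ge1$, if for all $p\in X$ and $0\le r\le R$ any two points of $A(p,r,R)$ lie in a continuum contained in $A(p,r/\lambda,\lambda R)$. It is \emph{$(Q,C_0)$-homogeneous} if for $0<r\le R$ a ball of radius $R$ contains at most $C_0(R/r)^Q$ points with mutual distances at least $r$. The infimum of such $Q$ is the Assouad dimension of $X$. The \emph{conformal dimension} of $X$ is the infimum of the Assouad dimensions of its quasisymmetric images.

\begin{theorem}\label{thm:main1}
Let $X$ be a compact annularly connected metric space of conformal dimension less than $2$. Then there is a distortion function $\eta$ such that every quasisymmetry of $X$ is $\eta$-quasi-M\"obius.
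\end{theorem}

The theorem covers the Julia sets of \cite{BLM} (see Section~\ref{s:prelim}). A non-planar example is the sponge obtained by cutting a cube into $b^3$ equal subcubes, keeping the $12b-16$ of them that meet an edge, and iterating. Its dimension is less than $2$ for $b\ge11$.

\begin{corollary}\label{cor:group}
For $X$ as in Theorem~\ref{thm:main1}, the group $\QS(X)$ is locally compact and totally disconnected in the topology of uniform convergence. If $X$ is homeomorphic to the Sierpi\'nski carpet, then $\QS(X)$ is discrete and countable.
\end{corollary}

For boundaries of Gromov hyperbolic groups we obtain a rigidity theorem of Mostow type. An action is called \emph{geometric} if it is isometric, proper and cocompact.

\begin{theorem}\label{thm:hyp}
Let $G$ be a one-ended hyperbolic group whose boundary $\partial G$ has no local cut points and has conformal dimension less than $2$. Then $G$ acts geometrically on a connected locally finite graph $\Gamma$ with the following properties.
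\begin{itemize}
\item[(i)] Every quasi-isometry of $\Gamma$ is at bounded distance from an automorphism of $\Gamma$.
\item[(ii)] Every finitely generated group quasi-isometric to $G$ acts geometrically on $\Gamma$.
\item[(iii)] There is a visual metric on $\partial\Gamma=\partial G$ for which every quasisymmetry is M\"obius, that is, preserves cross-ratios.
\end{itemize}
\end{theorem}

By Bowditch's theorem \cite{Bw1}, the boundary of a one-ended hyperbolic group has no local cut points unless the group is virtually Fuchsian or splits over a two-ended subgroup. The assumption on the dimension is satisfied by typical presentations with few relators.

\begin{theorem}\label{thm:generic}
Fix integers $m,n$ with $1\le n\le m-2$. Let $G$ be the group with $m$ generators and with $n$ relators chosen independently and uniformly among the cyclically reduced words of length $\ell$. With probability tending to $1$ as $\ell\to\infty$, the group $G$ is hyperbolic and $\partial G$ is a Menger curve of conformal dimension less than $2$. In particular, $G$ satisfies the conclusions of Theorem~\ref{thm:hyp}.
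\end{theorem}

Hyperbolicity and the topology of $\partial G$ are known here \cite{Ch}. What we add is the bound on the dimension and the rigidity.

We derive Theorem~\ref{thm:main1} from the following quantitative statement about maps between two spaces. It is our main result.

\begin{theorem}\label{thm:main2}
Let $Q<2$, and let $X$ and $Y$ be compact metric spaces that are $(Q,C_0)$-homogeneous and $\lambda$-annularly connected. Let $\xi\colon X\to Y$ be a homeomorphism.
\begin{itemize}
\item[(i)] If $\xi$ is quasisymmetric, then it is $\eta$-quasi-M\"obius, where $\eta$ depends only on $Q$, $C_0$ and $\lambda$.
\item[(ii)] If $\xi$ and $\xi^{-1}$ are H\"older continuous with an exponent $\alpha>Q-1$, then $\xi$ is $\eta$-quasi-M\"obius, where $\eta$ depends only on $Q$, $C_0$, $\lambda$ and $\alpha$.
\end{itemize}
\end{theorem}

Neither assumption on the spaces can be dropped. The circle is not annularly connected, and the $2$-sphere has dimension $2$. The threshold matters even for carpets, since Merenkov's doubled slit carpet is Ahlfors $2$-regular and has uncountably many quasisymmetries \cite{Me}. Our results say nothing about the classical Menger sponge, whose conformal dimension exceeds $2$.

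\subsection{Previous rigidity results for quasisymmetries}
The known results fall into two main families.

In the first family, the space has a rich supply of rectifiable curves, and quasisymmetries can be differentiated. Pansu \cite{Pa} treated the boundaries of quaternionic and octonionic hyperbolic spaces in this way. Bourdon and Pajot \cite{BP} and Xie \cite{Xi} treated Fuchsian buildings, whose boundaries are Menger curves, and proved the analog of Theorem~\ref{thm:hyp}~(i) for them. These methods use a Loewner metric or the special geometry of a building. A Loewner metric need not exist, and according to the recent preprint \cite{CJQ} the standard carpet has none in its quasisymmetry class. No rectifiable curves are used in our proof.

In the second family, one exploits subsets that are topologically distinguished. Kapovich and Kleiner \cite{KK} constructed hyperbolic groups whose boundaries are rigid even under homeomorphisms. Rigidity was established for Schottky sets of measure zero in \cite{BKM}, for the standard carpet in \cite{BM}, and for carpet Julia sets in \cite{BLM}, with later extensions in \cite{QYZ} and \cite{GYZ}. Where they apply, these theorems give more than ours, because they identify the quasisymmetries. In the other direction, some limit sets and Julia sets with local cut points are extremely flexible \cite{LMM, HL}.

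Kleiner's survey \cite{Kl} describes this circle of problems, including the rigidity of random groups. We know of no earlier result like Theorem~\ref{thm:generic} for such groups. We do not prove the stronger statement that each quasi-isometry of a generic group is close to a translation. Under the assumptions of Theorem~\ref{thm:hyp} alone, $G$ need not even have finite index in $\QS(\partial G)$, as buildings show.

The conformal dimension of small cancellation groups was estimated by Bourdon and Kleiner \cite{BoK} and by Mackay \cite{Ma2}. Mackay proved that it is $2+o(1)$ for generic groups with a fixed number of relators. This does not decide on which side of $2$ it lies. Our proof of the strict inequality refines their method of constructing $\ell^p$-cocycles. Annular connectedness was introduced into the subject by Mackay \cite{Ma1}, in an equivalent form.

\subsection{Main techniques and an outline of the proof of Theorem~\ref{thm:main2}}
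We take a Lipschitz bump function $u$ on $X$ and regard it as a function on $Y$. Let $V(u,s)$ be the sum of the squares of its oscillations over a cover of $Y$ by balls of radius $s$. The heart of the proof is a bound for $V(u,s)$ that is independent of $u$, $s$ and $\xi$.

Consider a ball of $Y$ on which $u$ has oscillation $\omega$. It may contain a ball of $X$ whose size is comparable to $\omega$, measured relative to the support of $u$. The total contribution of such balls is bounded, by a packing estimate in $X$. Otherwise, for \emph{every} value that $u$ takes on the ball, there is a continuum that is long in $Y$ and on which $u$ stays close to this value. These continua are arranged like the parallel segments that fill a square. As $Y$ has dimension less than two, they are crowded together, and $V(u,\cdot)$ must increase by a large factor at a slightly smaller scale.

Hence $V(u,s)$ either obeys a universal bound or grows like a power of $1/s$ (Section~\ref{s:var}). The second alternative is impossible if $\xi$ is quasisymmetric, however large its distortion.

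In Section~\ref{s:sep} we use annular connectedness to show that each level set of $u$ that separates two continua contains many points. Together with the bound for $V$, this limits the number of concentric annuli of $X$ that fit between two nearby continua of $Y$. The passage from such a statement to cross-ratios, in Section~\ref{s:proof}, follows the pattern of \cite{HK, BK1}. Sections~\ref{s:groups} and~\ref{s:generic} contain the applications.

\section{Quasisymmetric maps and related concepts}\label{s:prelim}
\noindent
All balls $B(x,r)$ are closed. A set is \emph{$r$-separated} if its points have mutual distances at least $r$. For a real-valued function $u$ we write $\osc(u,E)=\sup_Eu-\inf_Eu$. A \emph{distortion function} is a homeomorphism $\eta$ of $[0,\infty)$.

A homeomorphism $\xi\colon(X,d)\to(Y,d')$ is \emph{$\eta$-quasisymmetric} if
$$\frac{d'(\xi(x),\xi(y))}{d'(\xi(x),\xi(z))}\le\eta\bigg(\frac{d(x,y)}{d(x,z)}\bigg)$$
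for all distinct $x,y,z\in X$. The \emph{cross-ratio} of four distinct points is
$$[x_1,x_2,x_3,x_4]=\frac{d_{13}d_{24}}{d_{14}d_{23}},\qquad d_{ij}=d(x_i,x_j).$$
The map $\xi$ is \emph{$\eta$-quasi-M\"obius} if it sends each quadruple of cross-ratio $t$ to one of cross-ratio at most $\eta(t)$. Both classes of maps are closed under composition and inversion. Quasisymmetric maps are quasi-M\"obius, quantitatively. A quasi-M\"obius homeomorphism between compact spaces is quasisymmetric, and a family of $\eta$-quasi-M\"obius homeomorphisms is equicontinuous if it sends a fixed triple to uniformly separated triples. See \cite{He, Va}.

As in \cite{BK1}, we also use the quantity
$$\langle x_1,x_2,x_3,x_4\rangle=\frac{\min\{d_{13},d_{24}\}}{\min\{d_{14},d_{23}\}}.$$
If $\tau$ denotes its value, then
\begin{equation}\label{eq:cr}
\frac{\tau^2}{1+2\tau}\le[x_1,x_2,x_3,x_4]\le\tau(2+\tau).
\end{equation}
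Indeed, assume $d_{13}\le d_{24}$, and let $a\le b$ be the numbers $d_{14}$ and $d_{23}$. The cross-ratio equals $\tau d_{24}/b$, and we have $d_{24}\le2b+d_{13}$ and $b\le a+2d_{24}$.

Annular connectedness is preserved by quasisymmetric maps, as one sees directly from the definitions. The case $r=0$ of the condition says that
\begin{equation}\label{eq:lc}
\text{any two points of $B(p,R)$ lie in a continuum in $B(p,\lambda R)$.}
\end{equation}
For a continuum it is enough to verify the condition for $R=2r$, at the cost of changing $\lambda$; this is the formulation in \cite{Ma1}. For compact connected spaces, the conformal dimension defined above agrees with the Ahlfors regular conformal dimension \cite[Theorem~14.16]{He}.

Let us indicate why the carpet Julia sets of postcritically-finite maps satisfy our assumptions. This is not needed later. By \cite[Theorem~1.10]{BLM} they are porous, so their Assouad dimension is less than $2$ \cite{Lu}. By the same theorem and \cite{Bo}, such a set is quasisymmetric to a carpet in the sphere whose complementary regions are uniformly relatively separated round disks. For large $\lambda$, at most one of these disks meets both boundary circles of $A(p,r/\lambda,2\lambda r)$. Two points of the carpet in $A(p,r,2r)$ can be joined in this spherical annulus by a path that avoids the exceptional disk. The boundary of any other disk meets the larger annulus in a connected set, along which the path can be diverted.

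\section{Quadratic variation}\label{s:var}
\noindent
In this section and the next two, $X$, $Y$ and $\xi$ are as in Theorem~\ref{thm:main2}. We identify $X$ and $Y$ by means of $\xi$, so that we have one compact space with two metrics $d$ and $d'$. Balls for $d$ are denoted by $B$, and balls for $d'$ by $B'$. The \emph{data} are $Q$, $C_0$ and $\lambda$. In the present section we use only the part \eqref{eq:lc} of annular connectedness.

A \emph{bump function} with center $a$ and radius $R>0$ is the function
$$u(x)=\min\big\{1,\max\{0,\,2-d(a,x)/R\}\big\}.$$
It equals $1$ on $B(a,R)$, vanishes where $d(a,x)\ge2R$, and is $(1/R)$-Lipschitz for $d$. We measure its oscillation in the other metric. For $s>0$ put
$$V(u,s)=\sup_S\sum_{y\in S}\osc(u,B'(y,s))^2,$$
where $S$ runs over the sets that are $s$-separated for $d'$.

If $s\le\frac12\diam(Y)$, we define
$$\delta_s(x)=\min\{d(x,w): d'(x,w)\ge s\}>0.$$
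Thus
\begin{equation}\label{eq:delta}
d(x,z)<\delta_s(x)\quad\text{implies}\quad d'(x,z)<s.
\end{equation}

\begin{lemma}\label{lem:pack}
Let $L\ge1$, and consider finitely many points $x_i\in B(a,LR)$ and radii $0<r_i\le R$. Suppose that for each $i$ there are at most $n$ indices $j$ with $d(x_i,x_j)<r_i$. Then $\sum_ir_i^2\le CnR^2$, where $C$ depends only on $L$ and the data.
\end{lemma}

\begin{proof}
Fix $k\ge0$ and consider the indices with $2^{-k-1}R<r_i\le2^{-k}R$. Choose among them a maximal family whose points are $2^{-k-1}R$-separated. It has at most $C_0(2^{k+1}L)^Q$ members. Each of the indices $j$ under consideration satisfies $d(x_i,x_j)<r_i$ for some member $i$ of this family. So there are at most $nC_0(2^{k+1}L)^Q$ of them. We multiply by $4^{-k}R^2$ and sum over $k$. The series converges because $Q<2$.
\end{proof}

The next proposition is the main step of the paper. It holds for every homeomorphism $\xi$.

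\begin{proposition}[Growth of the variation]\label{prop:growth}
There is a constant $c>0$ depending only on the data, and for each $\eps\in(0,1)$ a constant $A>0$ depending only on $\eps$ and the data, such that
$$V(u,\eps s)\ge c\,\eps^{Q-2}\big(V(u,s)-A\big)$$
for all bump functions $u$ and all $s>0$.
\end{proposition}

\begin{proof}
If $s>\frac12\diam(Y)$, then $V(u,s)\le4C_0$, and we only have to take $A\ge4C_0$. So assume $s\le\frac12\diam(Y)$. Let $a$ and $R$ be the center and radius of $u$, let $S$ be $s$-separated for $d'$, and put
$$\omega_y=\osc(u,B'(y,s))\le1\qquad\text{for }y\in S.$$
We discard the points with $\omega_y=0$. Set $C_1=C_0(\lambda+2)^Q$, and fix $\kappa\in(0,1]$ such that
\begin{equation}\label{eq:kappa}
2\lambda\kappa\,C_1\eps^{-Q}\le\frac1{6\eps}.
\end{equation}
We call $y\in S$ \emph{round} if there is a point $x_y\in B'(y,\lambda s)$ with
$$0<u(x_y)<1\quad\text{and}\quad\delta_s(x_y)\ge\kappa R\omega_y.$$

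\medskip\noindent
\emph{Round points.} If $y$ is round, then $x_y\in B(a,2R)$, and $r_y:=\kappa R\omega_y\le R$. If $z$ is also round and $d(x_y,x_z)<r_y$, then $d'(x_y,x_z)<s$ by \eqref{eq:delta}, and so $d'(y,z)\le(2\lambda+1)s$. For given $y$ this leaves at most $C_0(2\lambda+1)^Q$ possibilities for $z$. Lemma~\ref{lem:pack} gives
\begin{equation}\label{eq:round}
\sum_{y\text{ round}}\omega_y^2\le C\kappa^{-2},
\end{equation}
where $C$ depends only on the data.

\medskip\noindent
\emph{The other points.} Put $t=\eps s$, and let $P$ be a maximal $t$-separated set for $d'$. For $z\in P$ write $o_z=\osc(u,B'(z,t))$. For $y\in S$ let
$$P_y=P\cap B'(y,(\lambda+2)s).$$
Then $\#P_y\le C_1\eps^{-Q}$, and each point of $P$ belongs to at most $C_1$ of the sets $P_y$.

Suppose that $y$ is not round. By \eqref{eq:lc} in $Y$, the set $u(B'(y,\lambda s))$ contains an open interval $J\sub(0,1)$ of length $\omega_y$. Let $\tau\in J$, and pick $x\in B'(y,\lambda s)$ with $u(x)=\tau$. Then $\delta_s(x)<\kappa R\omega_y$. By \eqref{eq:lc} in $X$, there is a continuum $K\sub B(x,\lambda\delta_s(x))$ that contains $x$ and a point $w$ with $d'(x,w)\ge s$. The Lipschitz property of $u$ gives
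$$|u-\tau|\le\lambda\kappa\omega_y\quad\text{on }K.$$

Since $K$ is connected, it contains a point at $d'$-distance $3it$ from $x$ for each integer $i$ with $0\le3it\le s$. There are at least $1/(3\eps)$ such integers. Each of these points lies in a ball $B'(z,t)$ with $z\in P_y$, and no ball of this kind contains two of them.

For $z\in P_y$, let $J_z$ be the closed $\lambda\kappa\omega_y$-neighborhood of the convex hull of $u(B'(z,t))$. It is an interval of length $o_z+2\lambda\kappa\omega_y$. We have just shown that every $\tau\in J$ lies in at least $1/(3\eps)$ of the intervals $J_z$. Integration over $J$ yields
$$\frac{\omega_y}{3\eps}\le\sum_{z\in P_y}o_z+2\lambda\kappa\omega_y\,C_1\eps^{-Q}.$$
By \eqref{eq:kappa} we get $\sum_{z\in P_y}o_z\ge\omega_y/(6\eps)$, and the Cauchy--Schwarz inequality gives
$$\sum_{z\in P_y}o_z^2\ge\frac{\eps^{Q-2}}{36C_1}\,\omega_y^2.$$

We now sum over the points $y$ that are not round, and use \eqref{eq:round}:
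$$V(u,\eps s)\ge\sum_{z\in P}o_z^2\ge\frac{\eps^{Q-2}}{36C_1^2}\bigg(\sum_{y\in S}\omega_y^2-C\kappa^{-2}\bigg).$$
Taking the supremum over $S$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor:gap}
Let $0\le\beta<2-Q$. There is a constant $M$, depending only on $\beta$ and the data, with the following property. If $u$ is a bump function with $V(u,s)=O(s^{-\beta})$ as $s\to0$, then $V(u,s)\le M$ for all $s>0$.
\end{corollary}

\begin{proof}
Choose $\eps$ so small that $c\,\eps^{Q-2}\ge4\eps^{-\beta}$, and put $M=2A$. If $V(u,s)>M$, then $V(u,\eps s)\ge2\eps^{-\beta}V(u,s)>M$ by Proposition~\ref{prop:growth}. By induction, $V(u,\eps^js)\ge2^j\eps^{-\beta j}M$ for all $j$. This contradicts the assumption.
\end{proof}

The constant $M$ does not depend on the constant implicit in $O(s^{-\beta})$. This is why the following crude estimate is enough.

\begin{lemma}\label{lem:apriori}
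Let $u$ be a bump function. If $\xi$ is quasisymmetric, then $V(u,s)=O(1)$ as $s\to0$. If $\xi^{-1}$ is $\alpha$-H\"older, then $V(u,s)=O(s^{2\alpha-Q})$ as $s\to0$.
\end{lemma}

\begin{proof}
In the H\"older case, $V(u,s)$ is a sum of $O(s^{-Q})$ terms of size $O(s^{2\alpha})$.

Now let $\xi^{-1}$ be $\eta_0$-quasisymmetric, and put $H=\max\{1,\eta_0(1)\}$. Let $a$ and $R$ be the center and radius of $u$. Since $Y$ is connected and $\xi^{-1}$ is uniformly continuous, $\delta_s\le R$ everywhere when $s$ is small. We fix such an $s$.

Let $w$ realize the minimum that defines $\delta_s(y)$. For $z\in B'(y,s)$ we have $d'(y,z)\le d'(y,w)$, and hence $d(y,z)\le H\delta_s(y)$. So $u$ has oscillation at most $2H\delta_s(y)/R$ on $B'(y,s)$, and this oscillation is zero unless $y\in B(a,(H+2)R)$. If $S$ is $s$-separated for $d'$, then $d(y,z)\ge\delta_s(y)$ for distinct $y,z\in S$. Lemma~\ref{lem:pack}, with $n=1$ and radii $\delta_s(y)$, now bounds $V(u,s)$ in terms of $H$ and the data.
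\end{proof}

\section{Separating sets}\label{s:sep}
\noindent
In an annularly connected space, a set that separates two large continua cannot be covered by a few small balls.

\begin{lemma}\label{lem:cut}
Let $K\in\N$, $\Delta\ge1$ and $\rho>0$, and put $t=(6\lambda^2)^{-K-1}\rho$. Let $E,F\sub Y$ be continua of $d'$-diameter at least $\rho$, and suppose that $x\in E$ and that $F$ meets $B'(x,\Delta\rho)$. If $v\colon Y\to\R$ is continuous, positive on $E$ and negative on $F$, then the set
$$\Sigma=\{v=0\}\cap B'(x,(\lambda\Delta+1)\rho)$$
contains $K$ points that are $t$-separated for $d'$.
\end{lemma}

\begin{proof}
All metric notions in this proof refer to $d'$. If the claim fails, then $\Sigma$ is covered by fewer than $K$ balls of radius $r=t$. As long as two of the centers are at distance at most $5\lambda^2r$, we drop one of them and replace $r$ by $6\lambda^2r$. The balls still cover $\Sigma$. We end up with a cover by balls of a common radius $r\le\rho/(6\lambda^2)$ whose centers have mutual distances greater than $5\lambda^2r$.

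Choose a continuum $\gamma\sub B'(x,\lambda\Delta\rho)$ that meets $E$ and $F$. Let $p_1,\dots,p_k$ be the centers of those balls of the cover that meet $\gamma$. The annulus $A(p_i,2r,2\lambda^2r)$ lies in $B'(x,(\lambda\Delta+1)\rho)$ and misses all balls of the cover. So $v$ has no zero in it. By annular connectedness, $v$ has a constant sign $\sigma_i\in\{-1,1\}$ on the sphere of radius $2\lambda r$ about $p_i$.

The balls $D_i=B'(p_i,2\lambda r)$ are pairwise disjoint. Define a function on $E\cup\gamma\cup F$ that equals $\sigma_i$ on $D_i$, and equals the sign of $v$ outside these balls. It takes the values $\pm1$ and is locally constant. Since $E\cup\gamma\cup F$ is connected, it is constant.

On the other hand, the sets $D_i$ are closed, disjoint, and of diameter less than $\rho$. Hence each of the continua $E$ and $F$ has a point outside their union. At these two points our function has opposite signs, which is a contradiction.
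\end{proof}

\begin{proposition}\label{prop:annuli}
Suppose that $V(u,s)\le M$ for all bump functions $u$ and all $s>0$. For each $\Delta\ge1$ there is $N\in\N$, depending only on $\Delta$, $M$ and the data, with the following property. Let $E$ and $F$ be continua of $d'$-diameter at least $\rho>0$ whose $d'$-distance is at most $\Delta\rho$. If $E\sub B(a,R)$, then $F$ contains a point $z$ with $d(a,z)<2^NR$.
\end{proposition}

\begin{proof}
Fix an integer $K>4M$, and choose $t$ and $x\in E$ as in Lemma~\ref{lem:cut}. Let $P$ be a maximal subset of $B'(x,(\lambda\Delta+1)\rho)$ that is $t$-separated for $d'$. By homogeneity, $\#P<N$ for some $N$ that depends only on $\Delta$, $K$ and the data.

Suppose that $d(a,\cdot)\ge2^NR$ on $F$. For $0\le j<N$, let $u_j$ be the bump function with center $a$ and radius $2^jR$. Then $u_j=1$ on $E$ and $u_j=0$ on $F$. The $N$ sets $\{0<u_j<1\}$ are pairwise disjoint, so one of them misses $P$. We fix the corresponding index $j$. Then $u_j$ takes only the values $0$ and $1$ on $P$.

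Lemma~\ref{lem:cut}, applied to $u_j-\frac12$, gives $K$ points in $B'(x,(\lambda\Delta+1)\rho)$ that are $t$-separated for $d'$ and at which $u_j=\frac12$. Each of them is within $d'$-distance $t$ of $P$. Therefore $V(u_j,t)\ge K/4>M$, contrary to the assumption.
\end{proof}

\section{Proof of Theorem~\ref{thm:main2}}\label{s:proof}
\noindent
In this proof, a quantity is called \emph{uniform} if it depends only on the data in case (i), and only on the data and $\alpha$ in case (ii). Cross-ratios for $d'$ are marked with a prime.

\medskip
\emph{Step I.} Put $\beta=0$ in case (i), and $\beta=\max\{0,Q-2\alpha\}$ in case (ii). Then $\beta<2-Q$, because $Q<2$ and $\alpha>Q-1$. By Lemma~\ref{lem:apriori} and Corollary~\ref{cor:gap}, there is a uniform constant $M$ such that $V(u,s)\le M$ for all bump functions $u$ and all $s>0$. So Proposition~\ref{prop:annuli} applies.

\medskip
\emph{Step II.} Let $\Delta\ge1$, and let $N$ be given by that proposition. We claim that
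\begin{equation}\label{eq:imp}
\langle x_1,x_2,x_3,x_4\rangle'\ge\frac1\Delta\quad\text{implies}\quad\langle x_1,x_2,x_3,x_4\rangle\ge\frac1{1+2^N\lambda^2}.
\end{equation}
Denote the last quadruple quantity by $\tau$. We may assume that $\tau<1$. By symmetry, we may also assume that $r:=d(x_1,x_3)\le d(x_2,x_4)$. Then $x_2$ and $x_4$ have $d$-distance at least $(1/\tau-1)r$ from $x_1$. Annular connectedness of $X$ gives continua $E\ni x_1,x_3$ and $F\ni x_2,x_4$ such that
$$E\sub B(x_1,\lambda r)\quad\text{and}\quad d(x_1,\cdot)\ge(1/\tau-1)r/\lambda\ \text{ on }F.$$
Put $\rho=\min\{d'(x_1,x_3),d'(x_2,x_4)\}$. Both continua have $d'$-diameter at least $\rho$, and their $d'$-distance is at most
$$\min\{d'(x_1,x_4),d'(x_2,x_3)\}\le\Delta\rho.$$
Proposition~\ref{prop:annuli} gives $(1/\tau-1)r/\lambda<2^N\lambda r$, and \eqref{eq:imp} follows.

\medskip
\emph{Step III.} By \eqref{eq:imp} and \eqref{eq:cr}, for every $\eps>0$ there is $\theta(\eps)>0$, with $\theta$ a uniform function, such that
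\begin{equation}\label{eq:small}
[x_1,x_2,x_3,x_4]<\theta(\eps)\quad\text{implies}\quad[x_1,x_2,x_3,x_4]'<\eps.
\end{equation}
The assumptions of the theorem are symmetric in $X$ and $Y$. So \eqref{eq:small} also holds with the two metrics exchanged. Exchanging $x_3$ and $x_4$ inverts the cross-ratio. It follows that for every $t>0$,
\begin{equation}\label{eq:large}
[x_1,x_2,x_3,x_4]\le t\quad\text{implies}\quad[x_1,x_2,x_3,x_4]'\le1/\theta(1/t).
\end{equation}
By \eqref{eq:small} and \eqref{eq:large}, the cross-ratio for $d'$ is bounded by a uniform, finite, non-decreasing function of the cross-ratio for $d$, and this function tends to $0$ at $0$. Such a function is dominated by a distortion function. This completes the proof. \qed

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Choose a quasisymmetric map of $X$ onto a $(Q,C_0)$-homogeneous space $X_0$ with $Q<2$. The space $X_0$ is annularly connected. We apply Theorem~\ref{thm:main2}~(i) to the quasisymmetries of $X_0$ and conjugate back.
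\end{proof}

\section{Groups of quasisymmetries}\label{s:groups}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Put $H=\QS(X)$, and let $T$ be the space of ordered triples of distinct points of $X$. Let $T_0,T_1\sub T$ be compact. By Theorem~\ref{thm:main1}, the maps $h\in H$ with $h(T_0)\cap T_1\ne\emptyset$ form an equicontinuous family, and so do their inverses. A uniform limit of such maps is an $\eta$-quasi-M\"obius homeomorphism, and hence lies in $H$. So the family is compact. In other words, $H$ acts properly on $T$. In particular, $H$ is locally compact.

Suppose that $H$ is not totally disconnected. A non-trivial connected locally compact group contains a non-trivial one-parameter subgroup \cite{MZ}. So there are $h\in H$ homotopic to the identity and $x\in X$ with $h(x)\ne x$.

Every neighborhood of $x$ contains a Jordan curve. Indeed, $X$ is locally arcwise connected by \eqref{eq:lc}. The endpoints of a small arc near $x$ can be joined by a second small arc that avoids a given interior point of the first, by annular connectedness. The union of the two arcs contains a Jordan curve.

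Choose a Jordan curve $J$ so close to $x$ that $J\cap h(J)=\emptyset$. The topological dimension of $X$ is at most its conformal dimension, and hence at most $1$. So every continuous map from a closed subset of $X$ to the circle extends to $X$ \cite[Theorem~VI.4]{HW}. We extend a map that is a homeomorphism on $J$ and constant on $h(J)$, and call the extension $\phi$. Then $\phi|_J$ and $\phi\circ h|_J$ are homotopic, but have different degrees. This contradiction shows that $H$ is totally disconnected.

By van Dantzig's theorem, $H$ has a compact open subgroup $U$. Now let $X$ be a carpet. Collapsing each peripheral circle to a point gives a $2$-sphere \cite{Wh}, on which $U$ acts continuously and faithfully. By Ker\'ekj\'art\'o's theorem, a compact group of homeomorphisms of the $2$-sphere is conjugate to a closed subgroup of $O(3)$ \cite{Ko}. As $U$ is totally disconnected, it is finite. So $H$ is discrete. It is countable because it is separable.
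\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
We use the following standard facts \cite{Bw2, BS}. Quasi-isometries between hyperbolic groups induce quasisymmetric maps of the boundaries. For non-elementary groups, two quasi-isometries with the same boundary map are at bounded distance from each other. The group $G$ acts properly and cocompactly on the space $T$ of triples of distinct points of $\partial G$. Finally, let $t_i$ be triples in a compact subset of $T$. Then a sequence $g_i\in G$ converges to $z\in\partial G$ if and only if two of the three entries of $g_it_i$ are close to $z$ for large $i$. In this case we write $g_it_i\to z$.

Since $\partial G$ is connected and has no local cut points, it is annularly connected by \cite[proof of Corollary~1.2]{Ma1}; see also \cite{BK2}. By Corollary~\ref{cor:group} and its proof, $H=\QS(\partial G)$ is totally disconnected and locally compact, and it acts properly on $T$. As $G$ acts properly and cocompactly on $T$, the homomorphism $G\to H$ is proper, and $H=G\cdot K$ for a compact set $K\sub H$.

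In particular, $H$ is compactly generated. It therefore acts vertex-transitively, with compact open stabilizers, on a connected locally finite graph $\Gamma$, called a Cayley--Abels graph \cite{KM}. The induced action of $G$ on $\Gamma$ is geometric, and an orbit map identifies $\partial G$ with $\partial\Gamma$.

We check that the automorphism of $\Gamma$ given by $h\in H$ has the boundary map $h$. Fix a vertex $o$ and a triple $t\in T$. Let $g_i\to z\in\partial G$, and write $hg_i=g_i'k_i$ with $g_i'\in G$ and $k_i\in K$. Then $g_i'(k_it)=h(g_it)\to h(z)$, and so $g_i'\to h(z)$. Since $Ko$ is finite, $hg_io$ is at bounded distance from $g_i'o$. Hence $hg_io\to h(z)$, as required.

A quasi-isometry of $\Gamma$ has a boundary map $h\in H$, and so it is at bounded distance from the automorphism $h$. This proves (i). A finitely generated group quasi-isometric to $G$ is hyperbolic, and it acts on $\partial G$ by quasisymmetries, properly and cocompactly on $T$. As above, it then acts geometrically on $\Gamma$, which is (ii). For (iii) we use a theorem of Mineyev \cite{Mi}: the boundary of a hyperbolic graph of bounded valence has a visual metric for which all automorphisms of the graph act by M\"obius maps.
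\end{proof}

\section{Proof of Theorem~\ref{thm:generic}}\label{s:generic}
\noindent
With probability tending to $1$, the group $G$ is hyperbolic and $\partial G$ is a Menger curve \cite[Theorem~4.18]{Ch}. In particular, $\partial G$ is connected and has no local cut points. It remains to bound the conformal dimension. For this we use the following part of a theorem of Bourdon and Kleiner.

\begin{theorem}\label{thm:BoK}\cite[Theorem~3.8]{BoK}
Let $G$ be a one-ended hyperbolic group and $p\ge1$. Consider the functions on $G$ whose differences along the edges of a Cayley graph are $p$-summable and which extend continuously to $G\cup\partial G$. If these functions separate the points of $\partial G$, then the conformal dimension of $\partial G$ is at most $p$.
\end{theorem}

\medskip
\emph{Step I. Overlaps of relators.} Put $P=\lceil3\log\ell\rceil$. A \emph{position} is one of the $2n\ell$ starting places in the cyclic words $r_1^{\pm1},\dots,r_n^{\pm1}$, where $r_1,\dots,r_n$ are the relators. For two given distinct positions and $t\le P$, the probability that the words of length $t$ starting there agree is at most
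\begin{equation}\label{eq:prob}
C(2m-1)^{-t},
\end{equation}
with $C$ depending only on $n$. To see this, rotate the relators so that neither word wraps around, and generate the letters one at a time. Each of the $t$ letters of the later occurrence is then prescribed by earlier letters. (A reduced word cannot overlap its own inverse.) Conditioning a reduced word to be cyclically reduced changes probabilities by a factor of at most $2$.

Since $2m-1\ge5$, the estimate \eqref{eq:prob} shows that, with probability tending to $1$, no word of length $P$ starts at two different positions. We assume this from now on, and we take $\ell$ large.

A \emph{face} is a cycle in the Cayley graph that is labeled by a relator. Greendlinger's lemma \cite[Chapter~V]{LS} says that a non-trivial cyclically reduced closed path contains a subpath of length greater than $\ell-3P$ that lies in a face. We use its standard consequences: faces are embedded; two distinct faces meet, if at all, in a path with fewer than $P$ edges; and a geodesic meets a face, if at all, in a path of length at most $\ell/2$.

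Let $|F\cap F'|$ denote the number of common edges of two faces. Suppose that $F$ is labeled by $r_i$. Let $N_t$ be the number of pairs that consist of a position in $r_i$ and a different position at which the same word of length $t$ starts. Since $j^2=j+2\sum_{t=2}^j(j-t+1)$, we have
$$\sum_{F'\ne F}|F\cap F'|^2=N_1+2\sum_{t=2}^{P}N_t.$$
By the law of large numbers, the frequency of each reduced word of fixed length $t$ in each relator tends to $1/(2m(2m-1)^{t-1})$ in probability. Hence $N_t/\ell^2\to n/(m(2m-1)^{t-1})$ in probability. By \eqref{eq:prob}, the terms with $t>t_0$ have total expectation $O(\ell^2(2m-1)^{-t_0})$, uniformly in $\ell$. Therefore
$$\frac1{\ell^2}\sum_{F'\ne F}|F\cap F'|^2\ \to\ \frac nm\bigg(1+2\sum_{t=2}^\infty(2m-1)^{1-t}\bigg)=\frac n{m-1}$$
in probability. The limit is less than $1$, because $n\le m-2$.

Put $N=\ell-41P$. With probability tending to $1$, we then have $\sum_{F'\ne F}(|F\cap F'|/N)^2<1$ for all faces $F$. These are finite sums, and there are only $n$ faces up to translation. So we can choose $p\in(1,2)$ and $\theta<1$ such that
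\begin{equation}\label{eq:theta}
\sum_{F'\ne F}\bigg(\frac{|F\cap F'|}N\bigg)^p\le\theta\quad\text{for all faces }F.
\end{equation}

\medskip
\emph{Step II. A tree of faces.} Fix an edge $e_0$. We define \emph{galleries} $(F_1,\dots,F_g)$ inductively, along with an \emph{entry} and an \emph{exit} for each of their faces. The first face is any face that contains $e_0$, and its entry is $e_0$. The exit $I(F_i)$ consists of the edges of $F_i$ whose distance from the entry, measured along $F_i$, is at least $20P$. It has at least $N$ edges. The next face $F_{i+1}$ is any face other than $F_i$ that contains an edge of $I(F_i)$, and its entry is $F_i\cap F_{i+1}$.

\begin{lemma}\label{lem:tree}
Distinct galleries have distinct last faces.
\end{lemma}

\begin{proof}
Suppose that $(F_1,\dots,F_g)$ and $(F_1',\dots,F_h')$ are distinct galleries with $F_g=F_h'$. Let $k\ge0$ be the length of their common initial segment. We choose the pair so that $g+h-2k$ is minimal.

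Going out along the first gallery and back along the second, we obtain a cyclic sequence of faces. It consists of the faces after the common segment, together with $F_k$ if $k\ge1$, where the common last face is counted once. By minimality these faces are pairwise distinct. Consecutive faces share an edge, which either lies in the exit of the earlier face, or is $e_0$. We choose a vertex of this edge for each consecutive pair. In each face we join the two chosen vertices by a shortest arc. These arcs have length at most $\ell/2$, and together they form a closed path.

Call the arcs in the faces other than $F_k$ and $F_g$ \emph{long}. Each long arc leads from the entry of its face to the exit, and so has length at least $20P$. There is at least one long arc. Otherwise, either the two galleries would coincide, or two consecutive faces of one gallery would be equal.

We cyclically reduce the closed path. Two arcs have fewer than $P$ edges in common, and at most two arcs are not long. So each long arc loses at most $3P$ edges at each end, and the reduced path is non-trivial. By Greendlinger's lemma, it has a subpath of length greater than $\ell-3P$ in some face $F$.

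This subpath has fewer than $P$ edges in common with each arc that belongs to a face other than $F$. In particular, it cannot contain all that is left of such an arc if the arc is long. So it is covered by at most one arc belonging to $F$, two arcs that are not long, and two long arcs at its ends. Its length is therefore at most $\ell/2+4P$. This is a contradiction for large $\ell$.
\end{proof}

By the lemma, a face that ends a gallery has a well-defined \emph{generation} $g$, entry and exit. If $g\ge2$, it also has a well-defined \emph{parent} $F_{g-1}$. If a face $F'\ne F$ contains an edge of $I(F)$, then $F$ is the parent of $F'$, and the edge lies in the entry of $F'$. If $F'$ contains $e_0$, then it has generation $1$. It follows that the exits are pairwise disjoint as sets of edges, and that none of them contains $e_0$.

\medskip
\emph{Step III. A cocycle.} We define an antisymmetric function $\omega$ on oriented edges. Orient $e_0$ and put $\omega(e_0)=1$. Suppose that $\omega$ has been defined on the exits of all faces of generation less than $g$, and let $F$ have generation $g$. Orient $F$, and let $D(F)$ be the sum of the values defined so far along its entry. On each edge of $I(F)$, oriented along $F$, we put
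$$\omega=-D(F)/\#I(F).$$
On all edges that never receive a value, we put $\omega=0$.

By the remarks after Lemma~\ref{lem:tree}, the sum of $\omega$ along every face is zero. The Cayley complex is simply connected, so $\omega$ is the differential of a function $f\colon G\to\R$.

We have $|D(F)|=1$ in generation $1$. If $F$ is the parent of $F'$, then
\begin{equation}\label{eq:decay}
|D(F')|\le\frac{|F\cap F'|}N\,|D(F)|.
\end{equation}
By \eqref{eq:theta}, the sum of $|D(F)|^p$ over generation $g$ is $O(\theta^g)$. Hence $\omega$ is $p$-summable.

By \eqref{eq:decay}, we also have
\begin{equation}\label{eq:sup}
|\omega|\le\frac1N\bigg(\frac PN\bigg)^{g-1}\quad\text{on the exits of generation }g.
\end{equation}
These exits lie within distance $g\ell$ of $e_0$. So $|\omega|$ decays exponentially with the distance from $e_0$. The sum of $|\omega|$ along a geodesic that stays far from $e_0$ is therefore uniformly small, and $f$ extends continuously to $G\cup\partial G$.

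\medskip
\emph{Step IV. Separation of boundary points.} Let $x,y\in\partial G$ be distinct, and let $\gamma$ be a geodesic line that joins them. We choose the edge $e_0$ on $\gamma$ as follows. If some face meets $\gamma$ in a path with more than $2P$ edges, we take a middle edge of this path. Otherwise we take any edge of $\gamma$.

In both cases, all faces containing $e_0$, with at most one exception, meet $\gamma$ in a path through $e_0$ with at most $2P$ edges. Their exits have no edge in common with $\gamma$. So generation $1$ contributes at most $\ell/(2N)$ to the sum of $|\omega|$ along $\gamma$. For $g\ge2$, the line $\gamma$ has at most $3g\ell$ edges in exits of generation $g$. By \eqref{eq:sup},
$$|f(x)-f(y)|\ge1-\frac\ell{2N}-\sum_{g=2}^\infty\frac{3g\ell}N\bigg(\frac PN\bigg)^{g-1}.$$
The right-hand side tends to $1/2$ as $\ell\to\infty$, and it does not depend on $x$ and $y$. So for large $\ell$, the functions $f$ obtained from the various edges $e_0$ separate the points of $\partial G$.

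By Theorem~\ref{thm:BoK}, the conformal dimension of $\partial G$ is at most $p<2$. Theorem~\ref{thm:hyp} now applies to $G$. \qed

\end{document}
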